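\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\gm}{{\mathfrak m}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Gaps in cohomology and complete intersections]{Smooth Varieties of Small
Codimension with a Gap in Their Cohomology are Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

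\begin{document}
\begin{abstract}
Evans and Griffith proved that a smooth complex variety of codimension 2 in
$\PP^n$, $n\geq 6$, is a complete intersection if its first deficiency module
vanishes. We prove an analogue in every codimension $c$: it suffices that the
first $c(c+1)(c+2)/3$ deficiency modules vanish, whatever the degree and
dimension. If $n\geq 8^c$, then any run of that many consecutive modules will do.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{deficiency modules} of $X\subset\PP^n$ are
$H^i_*(\cI_X)=\bigoplus_jH^i(\cI_X(j))$ for $1\leq i\leq\dim X$. They vanish for
a complete intersection. Our main result is a converse in which the number of
modules required to vanish depends only on the codimension.

\begin{theorem}\label{main}
Let $X\subset\PP^n_\CC$ be a smooth variety of codimension $c\geq2$, and set
$\kappa=c(c+1)(c+2)/3$. Suppose that, for some $s$ with $0\leq s\leq\dim X-\kappa$,
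$$
H^i_*(\cI_X)=0\qquad\text{for } s<i\leq s+\kappa .
$$
If $s\leq 1$, or if $n\geq 8^c$, then $X$ is a complete intersection.
\end{theorem}

The deficiency modules are local cohomology modules of the homogeneous
coordinate ring $A(X)$, so the case $s=0$ reads:

\begin{corollary}\label{depth}
If $X\subset\PP^n_\CC$ is smooth of codimension $c$ and is not a complete
intersection, then $\depth A(X)\leq c(c+1)(c+2)/3$.\qed
\end{corollary}

Hartshorne \cite{Ha} conjectured that a smooth $X$ with $\dim X>2c$ is a
complete intersection. In particular, his conjecture predicts that the depth of
$A(X)$ is bounded in terms of $c$ alone unless $X$ is a complete intersection.
For $c=2$ this prediction follows from the syzygy theorem of Evans and Griffith
\cite{EG}. To our knowledge it has remained open for every $c\geq3$, and
Corollary~\ref{depth} settles it. We do not prove Hartshorne's conjecture
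itself, and our bound is cubic where the conjectured one is linear.

Evans and Griffith also showed that a vector bundle of rank $r$ splits if its
\emph{first} $r-1$ intermediate cohomology modules vanish. Our method allows
these modules to be anywhere:

\begin{theorem}\label{bundles}
Let $V$ be a vector bundle of rank $r\geq 2$ on $\PP^n_\CC$, with $n\geq r^2$. If
$H^i_*(V)=0$ for $r-1$ consecutive values of $i$ in $[1,n-1]$, then $V$ is a
direct sum of line bundles.
\end{theorem}

Thus every intermediate cohomology module of an indecomposable rank 2 bundle on
$\PP^n$, $n\geq4$, is nonzero.

\smallskip
\noindent\textbf{Outline of the proof of Theorem~\ref{main}:}
Our use of an order ideal follows Eisenbud's proof that space curves are complete
intersections or Golod \cite{Eis}. There one replaces an ideal $I$ by $I/(g)$,
and uses a null-homotopy to turn a nonzero class in $\Tor$ into an element of a
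module whose rank does not depend on the Betti numbers. The order ideal of this
element then has small codimension, which leads to a contradiction.

We find the equations of $X$ one at a time. Given
$g_1,\dots,g_t\in I$ with independent differentials along $X$, our module of
small rank is the restriction $W$ of $I/(g_1,\dots,g_t)$ to $X$. Our
main tool is a connection, which is a homotopy for its own curvature
(Section~\ref{sec:tools}). In Section~\ref{sec:degrees} we deduce that the degree
of every class in $\Tor$ is a sum of Chern roots of the normal bundle. In
Section~\ref{sec:next}, for $s\leq1$, we show that the smallest remaining root is
the degree of a new equation, and that its order ideal in $W$ defines the empty
set. Section~\ref{sec:any} treats arbitrary $s$, and Theorem~\ref{bundles}.

\smallskip
\textbf{Convention:} Varieties are irreducible and projective over $\CC$. We
write $S=\CC[x_0,\dots,x_n]$, $\gm=(x_0,\dots,x_n)$, and $h$ for the hyperplane
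class. A \emph{minimal complex} is a bounded complex $F$ of finitely generated
graded free $S$-modules whose differential has image in $\gm F$. Bases are
homogeneous, and the \emph{degree} of a basis element is its internal degree. For
$Y\to\PP^n$, we write $F_Y$ for the corresponding complex of bundles on $Y$.

\section{What a gap means, and why the condition is interesting}

\subsection{Gaps and short complexes}
A gap in the cohomology of a sheaf lets us represent it by a shorter complex of
sums of line bundles. The construction goes back to Horrocks \cite{Ho}.

\begin{lemma}\label{complex}
Let $\cF$ be a coherent sheaf on $\PP^n$. Suppose that $H^i_*(\cF)$ is finitely
generated for $i=0$, of finite length for $0<i\leq s$, and zero for
$s<i\leq s+k$. There is a minimal complex
$$
F:\quad 0\to F_{n-1-s-k}\to\cdots\to F_0\to\cdots\to F_{-s}\to0
$$
with $H_{-i}(F)=H^i_*(\cF)$ for $0\leq i\leq s$ and no other homology. In
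particular, the only homology of $F_{\PP^n}$ is $H_0=\cF$.
\end{lemma}

\begin{proof}
Let $C$ be the \v Cech complex of $\bigoplus_j\cF(j)$ for the standard cover, and
let $F$ be the minimal free resolution of the truncation $\tau^{\leq s}C$. Some
variable is invertible on each summand of $C$, so $C\otimes^{\mathbf L}_S\CC=0$.
Hence $F\otimes_S\CC\simeq(\tau^{>s}C)\otimes_S^{\mathbf L}\CC[-1]$. The cohomology
of $\tau^{>s}C$ lies in degrees $\geq s+k+1$, and $\CC$ has projective dimension
$n+1$. So $F\otimes_S\CC$ lies in cohomological degrees $\geq s+k+1-n$.
\end{proof}

The length of $F$ is at most $n-1-k$. For us $k$ is fixed and $n$ is arbitrary,
so $F$ is only slightly shorter than the Hilbert syzygy theorem would guarantee.

\subsection{The interest of the condition}
The familiar criteria for complete intersections in arbitrary codimension bound
the degree of $X$ \cite{BEL,ESS,Deg}, the number of its equations \cite{Fa}, or
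their degrees \cite{BEL,IR}. Theorem~\ref{main} restricts none of these.
Cohomological criteria have mostly concerned codimension 2, where the Serre
correspondence supplies a vector bundle; see \cite{EG} and the recent
refinements in \cite{KS}. In codimension 3 the structure theorem of \cite{BE}
handles subcanonical varieties for which \emph{all} the deficiency modules vanish.

For bundles, the results closest to Theorem~\ref{bundles} that we know, apart
from \cite{EG}, require nearly all the intermediate cohomology to vanish. By
\cite{KPR}, a bundle of rank $\leq n-2$ splits if $H^i_*=0$ for $2\leq i\leq n-2$.
Rank 2 bundles with one further pair of nonzero modules are studied in \cite{MR}.

\begin{example}
The Grassmannian $G(1,4)\subset\PP^9$ and the spinor variety in $\PP^{15}$ have
codimensions $c=3$ and $c=5$. Neither is a complete intersection, although all
$2c$ of their deficiency modules vanish. So $\kappa$ cannot be replaced by $2c$.
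Hartshorne's conjecture would allow $2c+1$.
\end{example}

\subsection{Origin of the argument and AI contribution}
Besides \cite{Eis}, we draw on the following ideas. Order ideals of minimal
generators are central to \cite{EG}, and Ein \cite{Ein} gave a proof of the
splitting theorem by vanishing theorems over $\CC$. The curvature calculus is
Atiyah's \cite{At}. The ring of operators in Lemma~\ref{exterior} is a version of
Kirillov's family algebra; see \cite{Pa}. Exterior powers of monads are used in
\cite{KPR}, and Lemma~\ref{levels} is a weak graded form of the class inequality
of \cite{ABI}. This paper, including its proofs, was produced by an AI system.

\section{Previous results and reduction to an inductive step}\label{sec:start}

From now on $X$ satisfies the vanishing hypothesis of Theorem~\ref{main}. Let $I$
be its homogeneous ideal, $N$ its normal bundle, and $D=n-c$ its dimension. Then
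$D\geq\kappa\geq\max\{3c,\binom{c+1}2\}$.

For a bundle $V$ of rank $r$, put $\chi_V(z)=z^r+c_1(V)z^{r-1}+\cdots+c_r(V)$. We
say that $V$ \emph{has roots} $\mu_1,\dots,\mu_r\in\CC$ if
$\chi_V(z)=\prod(z-\mu_ih)$. For instance, $\cO(-j)$ has the root $j$.

\begin{lemma}\label{roots}
The bundle $N^*$ has roots $\nu_1,\dots,\nu_c$, all with positive real part.
\end{lemma}

\begin{proof}
By Barth's theorem \cite{Ba}, $H^i(\PP^n,\CC)\cong H^i(X,\CC)$ for $i\leq D-c$.
Hence $c_i(N)=\gamma_ih^i$ with $\gamma_i$ rational, and $N^*$ has roots defined by
$\sum\gamma_iz^{c-i}=\prod(z+\nu_i)$. By the Routh--Hurwitz criterion, it suffices
to show that $\det(\gamma_{2i-j})_{1\leq i,j\leq k}>0$ for $1\leq k\leq c$. This
determinant, multiplied by $h^{k(k+1)/2}$, is the Schur class of $N$ for the
partition $(k,k-1,\dots,1)$. The bundle $N$ is ample, being a quotient of
$T_{\PP^n}|_X$. By \cite[Theorem I]{FL}, the Schur class has positive degree on
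every subvariety of dimension $k(k+1)/2\leq D$.
\end{proof}

\begin{definition}
Forms $g_1,\dots,g_t\in I$ of degrees $a_1,\dots,a_t$ are \emph{transverse} if the
map $E:=\bigoplus\cO_X(-a_i)\to N^*$ that they define is injective on every fiber.
\end{definition}

The scheme $Z$ defined by transverse forms is smooth of codimension $t$ along
$X$. Each component of $Z$ has dimension $\geq n-t\geq c$, and so meets $X$. Thus
the forms are a regular sequence. If $t=c$, then $Z=X$ and $I=(g_1,\dots,g_c)$.
Our goal is therefore to lengthen a transverse sequence with $t<c$.

Fix such a sequence, possibly empty, and set
$$
\cJ=\cI_X/\cI_Z,\qquad W=N^*/E,\qquad Q_k=\wedge^kN^*/\wedge^kE\quad(1\leq k\leq c).
$$
By the Whitney formula we may number the roots so that $\nu_i=a_i$ for $i\leq t$
and $W=Q_1$ has roots $\nu_{t+1},\dots,\nu_c$.

Since $Z$ is a complete intersection of dimension $>D$, we have
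$H^0_*(\cJ)=I/(g_1,\dots,g_t)$ and $H^i_*(\cJ)=H^i_*(\cI_X)$ for $1\leq i\leq D$.
The latter modules have finite length because $X$ is smooth. Let $F$ be the
minimal complex that Lemma~\ref{complex} attaches to $\cJ$. Its length is at most
$$
L:=n-1-\kappa .
$$
Comparing Koszul complexes shows that
$\Tor_k(\cO_Z,\cO_X)\to\Tor_k(\cO_X,\cO_X)$ is the inclusion
$\wedge^kE\to\wedge^kN^*$. The sequence $0\to\cJ\to\cO_Z\to\cO_X\to0$ then gives
\begin{equation}\label{homology}
H_{k-1}(F_X)=Q_k\quad(1\leq k\leq c),
\end{equation}
and $F_X$ has no other homology.

\section{Tools}\label{sec:tools}

The first tool is the one on which \cite{Eis} rests.

\begin{theorem}[Generalized Principal Ideal Theorem \cite{EE}]\label{gpit}
Let $M$ be a finitely generated module over a Noetherian local domain $(R,P)$
containing a field. If $x\in PM$, then the order ideal
$\{\varphi(x):\varphi\in M^*\}$ has codimension at most $\rank M$.
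\end{theorem}

We need only the locally free case, which is due to Krull: the zero locus of a
section of a rank $w$ bundle is empty or has codimension $\leq w$.

\subsection{Connections as null-homotopies}
Let $Y$ be a smooth variety with a map to $\PP^n$ that is generically finite onto
its image, so that $h^d\neq0$ in $H^d(Y,\Omega_Y^d)$ for $d\leq\dim Y$. For a bundle
$U$ and a bounded complex of bundles $C$ on $Y$, set
$$
\cH(U,C)=\bigoplus_{p,q}\mathbb H^q(Y,\ U^*\otimes C\otimes\Omega_Y^p).
$$
We compute this from the total complex of smooth forms with values in
$U^*\otimes C$, using $\bar\partial$ and the differential of $C$.

By a partition of unity, every bundle $V$ has a $(1,0)$-connection $\nabla$, which
can be chosen to preserve a given subbundle. The operator
$$
\theta_V=\tfrac1{2\pi i}(\bar\partial\nabla+\nabla\bar\partial)
$$
is a $\bar\partial$-closed $(1,1)$-form with values in $\mathcal End(V)$. Its class
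does not depend on $\nabla$, and $\det(z-\theta_V)$ represents $\chi_V(z)$ \cite{At}.

Let $\xi$ be the operator of precomposition with $\theta_U$. Then $\cH(U,C)$ is a
$\CC[h,\xi]$-module, and the long exact sequences in either argument are
$\CC[h,\xi]$-linear. We will use four facts.
\begin{enumerate}
\item[(a)] On $\cH(U,V)$ the operators $\theta_V$ and $\xi$ agree. Indeed,
$\theta_V-\xi=\theta_{U^*\otimes V}$, and the connection on $U^*\otimes V$ gives a
null-homotopy for this operator.
\item[(b)] $\chi_U(\xi)$ annihilates $\cH(U,C)$, by the Cayley--Hamilton theorem.
\item[(c)] If $U$ has roots $\mu_i$ and $f(h,\xi)$ is a form of degree $d$, then
$f\cdot\mathrm{id}_U\in\cH(U,U)$ has trace $\sum_if(1,\mu_i)h^d$, by Newton's
identities.
\item[(d)] If the sheaves $H_i(C)$ are locally free, then so are the cycles and
boundaries of $C$. The truncations of $C$ are then complexes of bundles, and
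commute with pullback. If $f_i$ annihilates $\cH(U,H_i(C))$ for each $i$, then
$\prod f_i$ annihilates $\cH(U,C)$.
\end{enumerate}

\begin{definition}
A \emph{test triple} $(U,\chi,\mu)$ of order $u$ consists of a bundle $U$, a monic
polynomial $\chi\in\CC[z]$ of degree $u$ such that $h^u\chi(\xi/h)$ annihilates
$\cH(U,C)$ for all $C$, and a root $\mu$ of $\chi$. Let $\pi(z)$, of degree $<u$,
represent the idempotent of $\CC[z]/(\chi)$ supported at $\mu$. For $d\geq u-1$ put
$\pi_d=h^d\pi(\xi/h)$.
\end{definition}

As operators, $h\pi_d=\pi_{d+1}$ and $\pi_d\pi_e=\pi_{d+e}$. The simplest test
triple is $(\cO(-a),z-a,a)$, for which $\pi_d=h^d$. For any test triple,
\begin{equation}\label{line}
\pi_u\text{ annihilates }\cH(U,\cO(-j))\text{ if }j\neq\mu .
\end{equation}
To see this, note that $\xi=jh$ on this module by (a). So $\pi_u$ acts as
$\pi(j)h^u$, and $\chi(j)h^u$ acts as zero. Either $\chi(j)\neq0$ or $\pi(j)=0$.

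\subsection{Splitting a minimal complex}
The next lemma connects $\cH$ with $\Tor$. Write $G^\natural$ for a complex $G$
with its differential replaced by zero.

\begin{lemma}\label{split}
Let $G$ be a minimal complex of length $\leq L$. There are $\CC[h,\xi]$-linear maps
$$
\alpha:\cH(U,G_Y^\natural)\to\cH(U,G_Y),\qquad
\beta:\cH(U,G_Y)\to\cH(U,G_Y^\natural)
$$
with $\alpha\beta=h^L$ and $\beta\alpha=h^L$. If a basis element $g$ of degree $a$
is a cycle and $U=\cO(-a)$, we may arrange that $\alpha(g)=h^eg$ for some $e\geq0$.
\end{lemma}

\begin{proof}
Renumber so that $G$ lies in homological degrees $0,\dots,L$. Let $K$ be the
Koszul algebra over $S$ on generators $e_i$ with $de_i=x_i$. The map
$G\otimes_SK\to G\otimes_S\CC$ is a quasi-isomorphism to a complex with zero
differential. So each basis element $f$ of $G$ lifts to a homogeneous cycle $z_f$
of $G\otimes K$, and we may take $z_g=g$. The $K$-linear chain map
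$$
\Phi:G^\natural\otimes K\to G\otimes K,\qquad f\mapsto z_f,
$$
is an isomorphism by Nakayama's lemma. Both $\Phi$ and $\Phi^{-1}$ carry $G_i$ into
$\bigoplus_{p=0}^iG_{i-p}\otimes K_p$.

Adjoin a central variable $h$. Let $K'\subset K[h]$ be the exterior algebra over
$S[h]$ on the elements $y_i=he_i$, so that $dy_i=hx_i$ and $h^pK_p\subset K'$. Let
$\Delta$ act on $G_i^\natural$ as $h^i$, and set
$$
\alpha=\Phi\Delta,\qquad\beta=h^L\Delta^{-1}\Phi^{-1}.
$$
The components $G_i\to G_{i-p}\otimes K_p$ of these chain maps carry the factors
$h^i$ and $h^{L-i+p}$ respectively. Both exponents are at least $p$, so $\alpha$
and $\beta$ are defined over $K'$. Their composites are $h^L$.

Let $\omega$ be a Fubini--Study form representing the hyperplane class. Since
$H^1(\Omega^1_{\PP^n}(1))=0$, there are $\cO(1)$-valued $(1,0)$-forms $\eta_i$ with
$\bar\partial\eta_i=\omega x_i$. Let $\mathcal M$ be the direct sum, over all $j$,
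of the spaces of smooth forms on $Y$ with values in $U^*(j)$. Letting $h$ and
$y_i$ act as $\omega$ and $\eta_i$ makes $(\mathcal M,\bar\partial)$ a differential
$K'$-module, with signs given by parity, and the action commutes with $\xi$. The
part of $G\otimes_S\mathcal M$ of internal degree $0$ computes $\cH(U,G_Y)$, and
similarly for $G^\natural$. Applying $-\otimes_{K'}\mathcal M$ to $\alpha$ and
$\beta$ gives the required maps.
\end{proof}

\section{The degrees in \texorpdfstring{$F$}{F} are sums of roots}\label{sec:degrees}

We return to the notation of Section~\ref{sec:start}. Call
$T\subset\{1,\dots,c\}$ \emph{admissible} if the number $\nu_i$ is a root of $W$ for
some $i\in T$. Put $\nu_T=\sum_{i\in T}\nu_i$, and
$$
\delta_k=k(c-k),\qquad b_k=\delta_k+\max\{\delta_k,1\},\qquad
b=\sum_{k=2}^cb_k=2\binom{c+1}3-2c+3 .
$$
Since $\kappa=2\binom{c+1}3+c^2+c$, we have
\begin{equation}\label{budget}
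L+b+c^2+1=n-3c+3\leq D .
\end{equation}

\begin{lemma}\label{exterior}
Suppose that $Y\to\PP^n$ factors through $X$, and let $(U,\chi,\mu)$ be a test
triple of order $u$ on $Y$. If $\mu\neq\nu_T$ for every admissible $T$ with $k$
elements, then $\pi_{b_k+u-1}$ annihilates $\cH(U,Q_k)$.
\end{lemma}

\begin{proof}
Choose a connection on $N^*$ preserving $E$, and let $\theta=\theta_{N^*}$. Let the
variable $z_i$ act on forms with values in $U^*\otimes(N^*)^{\otimes k}$ by applying
$\theta$ to the $i$-th copy of $N^*$. These operators commute with one another,
with $\xi$, and with $\bar\partial$. Symmetric polynomials in them descend to
$\wedge^kN^*$ and to $Q_k$. Thus $\cH(U,Q_k)$ is a module over the graded ring
$P=\CC[h,\xi][z_1,\dots,z_k]^{\mathfrak S_k}$. We claim that it is annihilated by:
\begin{enumerate}
\item[(i)] the $k$ coefficients of the remainder of $\prod_{j=1}^c(z-\nu_jh)$ on
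division by $\prod_{i=1}^k(z-z_i)$;
\item[(ii)] $\varepsilon=\prod_{i=1}^k\prod_{j>t}(z_i-\nu_jh)$;
\item[(iii)] $\ell=z_1+\cdots+z_k-\xi$.
\end{enumerate}

Relation (iii) is fact (a). For (i) and (ii), replace
$\prod_{j}(z-\nu_jh)$ and $\prod_{j>t}(z-\nu_jh)$ by the cohomologous
polynomials $\det(z-\theta)$ and $\det(z-\theta_W)$. The claims become polynomial
identities in the entries of a matrix $\theta$ preserving the subspace $E$. It is
enough to check them for complex matrices with distinct eigenvalues $\lambda_i$.
Choose an eigenbasis $v_1,\dots,v_c$ whose first $t$ vectors span $E$. The products
$\wedge_{i\in T}v_i$ with $T\not\subset\{1,\dots,t\}$ form a basis of $Q_k$, and a
symmetric polynomial acts on such a product by its value at
$(\lambda_i)_{i\in T}$. For (i) and (ii) this value is zero.

Let $B$ be the quotient of $P$ by $h^u\chi(\xi/h)$ and the elements in (i). The
standard presentation of the cohomology of a Grassmannian gives
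$$
B/hB=H^{2*}(\mathrm{Gr}(k,\CC^c),\CC)\otimes\CC[\xi]/(\xi^u),
$$
which vanishes in degrees $>\delta_k+u-1$. Since $P$ is a polynomial ring in $k+2$
variables, the $k+1$ relations together with $h$ form a regular sequence. So $B$ is
free over $\CC[h]$, with generators of degrees $\leq\delta_k+u-1$. Consequently
$B_d\to\bar B:=B/(h-1)$ is bijective for $d\geq\delta_k+u-1$.

The ring $\bar B$ is Artinian. Each of its points consists of a root of $\chi$ and a
factor $\prod_{i\in T}(z-\nu_i)$ of $\prod_j(z-\nu_j)$, with $|T|=k$. In the local
rings at points with $\xi\neq\mu$ we have $\pi=0$. At a point with $\xi=\mu$, either
$T$ is admissible and $\ell$ is a unit, or $T$ is not admissible and $\varepsilon$
is a unit. Hence $\pi=p\ell+q\varepsilon$ for some $p,q\in\bar B$.

If $k>t$, every $T$ is admissible and we may take $q=0$. If $k\leq t$, then
$\deg\varepsilon=k(c-t)\leq\delta_k$. In either case the equation lifts to $B_d$
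for $d=b_k+u-1$, and $\pi_d\in(\ell,\varepsilon)B$.
\end{proof}

\begin{theorem}\label{degrees}
The degree of each basis element of $F$ equals $\nu_T$ for some admissible $T$.
\end{theorem}

\begin{proof}
Suppose that a degree $a$ is not of this form. Take $Y=X$ and $U=\cO(-a)$. By
\eqref{homology}, Lemma~\ref{exterior} and (d), the element $h^{b_1+b}$
annihilates $\cH(U,F_X)$. By Lemma~\ref{split}, $h^{L+b_1+b}$ annihilates
$\cH(U,F^\natural_X)$, which has $\cH(U,U)$ as a summand. Thus $h^{L+b_1+b}=0$ on
$X$. Since $b_1=2c-2\leq c^2+1$, this contradicts \eqref{budget}.
\end{proof}

\section{From a root to a transverse equation}\label{sec:next}

In this section $s\leq1$. Let $\mu$ be a root of $W$ with least real part. By
Lemma~\ref{roots}, every admissible $T$ satisfies $\re\nu_T\geq\re\mu$, with strict
inequality if $|T|\geq2$. This has two consequences. By Theorem~\ref{degrees},
every basis element of $F$ has degree $\geq\re\mu$. By Lemma~\ref{exterior} and (d),
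if the nonzero homology sheaves of a complex $C$ are $Q_2,\dots,Q_c$, then
\begin{equation}\label{higher}
\pi_{b+(c-1)(u-1)}\text{ annihilates }\cH(U,C)
\end{equation}
for every test triple $(U,\chi,\mu)$ of order $u$.

\begin{theorem}\label{exists}
The number $\mu$ is an integer, and $F_0$ has a basis element $g$ of degree $\mu$.
This element is a cycle.
\end{theorem}

\begin{proof}
A basis element of $F$ of degree $\mu$ has the least possible degree. By
minimality it is a cycle and not a boundary, so it lies in $F_0$ or $F_{-1}$.
Suppose that none lies in $F_0$. Let $M\subset F_{-1}$ be the span, possibly zero, of
the basis elements of degree $\mu$. Then $G=F/M$ is a minimal complex of length
$\leq L$ with no basis element of degree $\mu$.

By \eqref{homology}, the homology of $G_X$ consists of $Q_2,\dots,Q_c$ in positive
homological degrees, together with a bundle $U=H_0(G_X)$ that fits into an exact
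sequence
$$
0\to W\to U\to M_X\to0 .
$$
Set $\chi(z)=(z-\mu)\prod_{j>t}(z-\nu_j)$. By (b), applied to $W$ and to the summands
$\cO(-\mu)$ of $M_X$, the triple $(U,\chi,\mu)$ is a test triple, of order $u\leq c+1$.

By \eqref{line}, $\pi_u$ annihilates $\cH(U,G_X^\natural)$. So
$\pi_{L+u}=\alpha\pi_u\beta$ annihilates $\cH(U,G_X)$. Now use the exact sequence
$$
\cH(U,G_X)\to\cH(U,U)\to\cH(U,\tau_{\geq1}G_X)
$$
and \eqref{higher}. They show that $\pi_d$ annihilates $\cH(U,U)$ for
$$
d=L+u+b+(c-1)(u-1)\leq L+b+c^2+1\leq D .
$$
But by (c) the trace of $\pi_d\cdot\mathrm{id}_U$ is $mh^d$, where $m\geq1$ is the
multiplicity of $\mu$ as a root of $U$. This is nonzero, a contradiction.
\end{proof}

Let $g_{t+1}\in I$ be a form of degree $\mu$ representing the class of $g$ in
$H_0(F)=I/(g_1,\dots,g_t)$.

\begin{theorem}\label{transverse}
The forms $g_1,\dots,g_{t+1}$ are transverse.
\end{theorem}

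\begin{proof}
We must show that the section of $W(\mu)$ given by $g_{t+1}$ vanishes nowhere.
Otherwise, by Theorem~\ref{gpit}, the locus defined by its order ideal has a
component of dimension $\geq D-c$. Let $Y$ be a resolution of singularities of
this component, and use the test triple $(U,z-\mu,\mu)$ with $U=\cO_Y(-\mu)$. In the
exact sequence
$$
\cH(U,\tau_{\geq1}F_Y)\to\cH(U,F_Y)\to\cH(U,W_Y),
$$
the class of the cycle $g$ maps to zero, by the choice of $Y$. Thus $h^bg=0$, by
\eqref{higher}. With $\alpha$ as in Lemma~\ref{split} we get $h^b\alpha(g)=0$, and
applying $\beta$ gives $h^{L+b}g=0$ in $\cH(U,F_Y^\natural)$. Since $g$ is a basis
element, $h^{L+b}=0$ on $Y$. But $L+b<D-c\leq\dim Y$ by \eqref{budget}, a
contradiction.
\end{proof}

\section{Gaps in arbitrary position}\label{sec:any}

For general $s$ we use Theorem~\ref{degrees} only to bound the number of
distinct degrees in $F$. Say that a minimal complex has \emph{class at most $l$} if
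it has a basis divided into levels $0,\dots,l$, with the differential taking each
level into the span of the lower ones. If only $l+1$ distinct degrees occur, then
ordering by degree shows that the class is at most $l$.

\begin{lemma}\label{levels}
If a minimal complex $G$ has class at most $l<n$ and $G_{\PP^n}$ is exact, then $G=0$.
\end{lemma}

\begin{proof}
Otherwise let $a$ be the least degree of a basis element, and let $M$ be the span
of the basis elements of degree $a$. It is a subcomplex with zero differential.
Take $Y=\PP^n$ and $U=\cO(-a)$. Filtering $G/M$ by level and using \eqref{line}, we
see that $h^{l+1}$ annihilates $\cH(U,(G/M)_Y)$. By exactness this module is
isomorphic to $\cH(U,M_Y)$. So $h^{l+1}=0$ on $\PP^n$, which is false.
\end{proof}

For a partition $\lambda$, let $S_\lambda G\subset G^{\otimes|\lambda|}$ be the image of
the Young idempotent, where permutations act with the Koszul signs. This
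construction commutes with passing to the fiber at a point and, on fibers, with
taking homology. If $G$ is minimal of class at most $l$, then $S_\lambda G$ is
minimal of class at most $|\lambda|l$, because permutations preserve the sum of the
levels of the factors. By \cite{BR}, a graded vector space $A$ whose even and odd
parts have dimensions $p$ and $q$ satisfies
\begin{equation}\label{hook}
S_\lambda A=0\iff\lambda_{p+1}>q .
\end{equation}

\begin{theorem}\label{any}
If $n\geq8^c$, then $I$ is generated by $c$ elements.
\end{theorem}

\begin{proof}
Take $t=0$, so that $H_0(F)=I$, and put $m=2^{c-1}$. By Theorem~\ref{degrees}, at
most $2m-1$ degrees occur in $F$, so $F$ has class at most $2m-2$. Let $\lambda$
have $m+1$ rows of length $m$. Then \eqref{hook} says that $S_\lambda A=0$ exactly
when $p\leq m$ and $q\leq m-1$.

The homology of the fiber of $F$ at a point of $\PP^n$ has $(p,q)=(1,0)$ off $X$. On
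$X$ it has $(p,q)=(m,m-1)$, by \eqref{homology}. Hence $S_\lambda F$ is exact on
$\PP^n$. Its class is at most $m(m+1)(2m-2)<8^c\leq n$, so $S_\lambda F=0$ by
Lemma~\ref{levels}.

Applying \eqref{hook} to $F\otimes_S\CC$, we find that $F$ has total rank at most
$2m-1$. This is already the total rank of the homology of $F_X$. Therefore
$\rank F_i=\rank H_i(F_X)$ for all $i$. In particular $F_{-1}=0$ and $\rank F_0=c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundles}]
Lemma~\ref{complex} gives a minimal complex $G$ of length $\leq n-r$ representing
$V$. Let $a$ be the degree of a basis element, and take $Y=\PP^n$ and $U=\cO(-a)$.
By (a) and the Cayley--Hamilton theorem, $\chi_V(ah)$ annihilates $\cH(U,V)$. By
Lemma~\ref{split}, $h^{n-r}\chi_V(ah)$ annihilates $\cH(U,U)$. Since $h^n\neq0$, the
number $a$ is a root of $V$.

Thus $G$ has class at most $r-1$. For $\lambda=(1^{r+1})$, the complex $S_\lambda G$ is
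exact on $\PP^n$ and has class at most $r^2-1<n$, so it is zero. By \eqref{hook},
$G_i=0$ for odd $i$. The differential of $G$ is therefore zero, and $V$ is the
sheafification of $G_0$.
\end{proof}

\medbreak
\noindent\textbf{Conclusion of the proof of Theorem~\ref{main}:}
If $s\leq1$, start with the empty sequence and apply Theorems~\ref{exists}
and~\ref{transverse} $c$ times. This gives $c$ transverse forms, which generate $I$
by Section~\ref{sec:start}. If $n\geq8^c$, apply Theorem~\ref{any}.\qed

\begin{thebibliography}{KPR03}

\bibitem[ABI07]{ABI} L.~Avramov, R.-O.~Buchweitz and S.~Iyengar,
\emph{Class and rank of differential modules}, Invent. Math. \textbf{169} (2007).

\bibitem[Ati57]{At} M.~Atiyah, \emph{Complex analytic connections in fibre
bundles}, Trans. Amer. Math. Soc. \textbf{85} (1957).

\bibitem[Bar70]{Ba} W.~Barth, \emph{Transplanting cohomology classes in
complex-projective space}, Amer. J. Math. \textbf{92} (1970).

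\bibitem[BE77]{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for
finite free resolutions, and some structure theorems for ideals of codimension 3},
Amer. J. Math. \textbf{99} (1977).

\bibitem[BEL91]{BEL} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing
theorems, a theorem of Severi, and the equations defining projective varieties},
J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[BR87]{BR} A.~Berele and A.~Regev, \emph{Hook Young diagrams with
applications to combinatorics and to representations of Lie superalgebras},
Adv. Math. \textbf{64} (1987).

\bibitem[Deg26]{Deg} \emph{On projective varieties of degree less than their
dimension}, arXiv:2612.15357.

\bibitem[EE76]{EE} D.~Eisenbud and E.~G.~Evans, \emph{A generalized principal
ideal theorem}, Nagoya Math. J. \textbf{62} (1976).

\bibitem[EG81]{EG} E.~G.~Evans and P.~Griffith, \emph{The syzygy problem},
Ann. of Math. \textbf{114} (1981).

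\bibitem[Ein85]{Ein} L.~Ein, \emph{An analogue of Max Noether's theorem},
Duke Math. J. \textbf{52} (1985).

\bibitem[Eis26]{Eis} D.~Eisenbud, \emph{Curves in $\PP^3$ are complete
intersections or Golod}, arXiv preprint, November 2026.

\bibitem[ESS18]{ESS} D.~Erman, S.~Sam and A.~Snowden, \emph{Strength and
Hartshorne's Conjecture in high degree}, arXiv:1804.09730.

\bibitem[Fal81]{Fa} G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige
Durchschnitte}, Invent. Math. \textbf{62} (1981).

\bibitem[FL83]{FL} W.~Fulton and R.~Lazarsfeld, \emph{Positive polynomials for
ample vector bundles}, Ann. of Math. \textbf{118} (1983).

\bibitem[Har74]{Ha} R.~Hartshorne, \emph{Varieties of small codimension in
projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[Hor64]{Ho} G.~Horrocks, \emph{Vector bundles on the punctured spectrum of
a local ring}, Proc. London Math. Soc. \textbf{14} (1964).

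\bibitem[IR12]{IR} P.~Ionescu and F.~Russo, \emph{Manifolds covered by lines and
the Hartshorne Conjecture for quadratic manifolds}, arXiv:1209.2047.

\bibitem[KPR03]{KPR} N.~Mohan Kumar, C.~Peterson and A.~P.~Rao, \emph{Monads on
projective spaces}, Manuscripta Math. \textbf{112} (2003).

\bibitem[KS25]{KS} M.~Kummini and A.~Subramanian, \emph{On codimension-two
subcanonical varieties inside $\PP^n$}, arXiv:2511.19962.

\bibitem[MR]{MR} F.~Malaspina and A.~P.~Rao, \emph{Rank two bundles on $\PP^n$ with
isolated cohomology}, arXiv preprint.

\bibitem[Pan04]{Pa} D.~Panyushev, \emph{Weight multiplicity free representations,
$\mathfrak g$-endomorphism algebras, and Dynkin polynomials}, J. London Math. Soc.
\textbf{69} (2004).

\end{thebibliography}
\end{document}
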